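\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\sn}[1]{\|\widehat{#1}\|_1}
\newcommand{\rd}[1]{[#1]}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}

\title{Boolean Functions with Small Spectral Norm are\\ Majorities of Polynomially Many Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove structure theorems for Boolean functions of small spectral norm in which the bounds are polynomial in the norm and independent of the number of variables. Let $f:\Z_2^n\to\{0,1\}$ satisfy $\sn f\le A$.
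\begin{enumerate}
\item The value of $f$ is determined by membership in $O(A^5)$ subspaces. This is a polynomial bound for Cohen's idempotent theorem in its coset ring form.
\item $f$ is a threshold of a signed sum of $O(A^7)$ indicators of subspaces. Such a sum, suitably scaled, approximates $f$ at every point.
\item $f$ is a sum of integer-valued functions of total spectral norm at most $A+1$, each living on a subquotient of dimension $O(A^6)$.
\end{enumerate}
These results extend to $\Z_p^n$ for every fixed prime $p$. We do not settle whether $f$ \emph{equals} a signed sum of $\poly(A)$ indicators of subspaces. We reduce that question to integer-valued functions of $\poly(A)$ variables, and answer its analog for subcubes affirmatively.
\end{abstract}

\section{Introduction}

The spectral norm $\sn f=\sum_\alpha|\hat f(\alpha)|$ is a basic measure of complexity in learning theory, in communication complexity and in harmonic analysis. The indicator of a subspace of $\Z_2^n$ has spectral norm $1$, so every Boolean combination of a few subspaces has bounded norm. Cohen's idempotent theorem \cite{Coh60} gives the converse for infinite abelian groups: a set whose indicator has finite norm belongs to the ring of sets generated by finitely many cosets.

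On a finite group this statement needs a bound to have any content. Green and Sanders \cite{GS08} proved that a Boolean function with $\sn f\le A$ can be written as
\begin{equation}\label{eq:GS}
f=\sum_{i=1}^{L}\pm\ind{U_i},
\end{equation}
where the $U_i$ are subspaces and $L$ is doubly exponential in $O(A^4)$. Sanders \cite{San19} lowered $L$ to $\exp(A^{3+o(1)})$. Shpilka, Tal and Volk \cite{STV17} showed that $f$ has a parity decision tree of size $2^{A^2}n^{2A}$, and suggested that polynomial bounds might hold in both results. For parity decision trees this fails, as the example of Chattopadhyay, Mande and Sherif \cite{CMS20} shows. For \eqref{eq:GS} it is open.

Polynomial bounds are available if $f$ is described as the sign of a sum of characters. With $O(A^2/\epsilon)$ characters one can compute $f$ on all but an $\epsilon$ fraction of the inputs \cite{KM93}, and with $O(nA^2)$ characters one can compute it everywhere \cite{BS92,Gro97}. The factor $n$ is needed already for the AND function.

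Each of these descriptions thus gives up one of three things: being correct on every input, being independent of $n$, or having size polynomial in $A$. Here we obtain all three.

\subsection{Our results}

Throughout the paper $A\ge1$.

\begin{theorem}\label{thm:main}
Let $f:\Z_2^n\to\{0,1\}$ satisfy $\sn f\le A$.
\begin{enumerate}
\item There are $O(A^5)$ subspaces such that $f(x)$ depends only on which of them contain $x$.
\item There are $m=O(A^7)$ subspaces $U_i$ and signs $s_i\in\{\pm1\}$ such that, for every $x$,
\[
f(x)=1\quad\Longleftrightarrow\quad\sum_{i=1}^m s_i\ind{U_i}(x)>0 .
\]
\end{enumerate}
\end{theorem}

Thus $f$ is the majority of $O(A^7)$ conditions of the form $x\in U$ or $x\notin U$. The exponent $7$ cannot be replaced by any number below $2$ (Remark~\ref{rem:lower}). The second part follows from the next theorem, which says that the polynomial version of \eqref{eq:GS} is true up to scaling and rounding.

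\begin{theorem}\label{thm:uniform}
Let $f:\Z_2^n\to\Z$ satisfy $\sn f\le A$, and let $0<\epsilon<1/2$. There are $m=O\big(A^6(A+\log\frac1\epsilon)/\epsilon^2\big)$ subspaces $U_i$, signs $s_i$ and a number $\theta>0$ with $\theta m\le 3A$, such that
\[
\Big|f(x)-\theta\sum_{i=1}^m s_i\ind{U_i}(x)\Big|\le\epsilon\qquad\text{for every }x.
\]
\end{theorem}

For real-valued $f$ no bound independent of $n$ is possible (Remark~\ref{rem:real}).

Our third result is exact. Call $g$ \emph{$d$-local} if there are subspaces $V\subseteq W$ with $\dim(W/V)\le d$ such that $g$ vanishes outside $W$ and is constant on the cosets of $V$. Such a $g$ is in effect a function of $d$ variables.

\begin{theorem}\label{thm:local}
Let $f:\Z_2^n\to\Z$ satisfy $\sn f\le A$. Then $f$ is a sum of at most $A+1$ integer-valued $O(A^6)$-local functions whose spectral norms add up to at most $A+1$.
\end{theorem}

Let $L(A,n)$ be the least $L$ such that every $f:\Z_2^n\to\Z$ with $\sn f\le A$ has a representation \eqref{eq:GS} with at most $L$ terms.

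\begin{corollary}\label{cor:reduction}
$L(A,n)\le(A+1)\cdot L(A+1,O(A^6))$. In particular, if $L(A,n)\le\poly(A,n)$ then $L(A,n)\le\poly(A)$.
\end{corollary}

Up to a factor of $3$, the spectral norm is the least value of $\sum|c_i|$ over all representations $f=\sum c_i\ind{U_i}$ with real coefficients. The polynomial version of \eqref{eq:GS} therefore asks whether real coefficients can be made integers at polynomial cost. For subcubes they can.

\begin{theorem}\label{thm:subcube}
Let $f:\{0,1\}^n\to\Z$, and suppose that $f=\sum_i c_i\ind{C_i}$, where the $C_i$ are subcubes, $c_i\in\R$ and $\sum_i|c_i|\le M$. Then $f$ is a signed sum of at most $M^2$ indicators of subcubes.
\end{theorem}

Theorems~\ref{thm:main}, \ref{thm:uniform} and \ref{thm:local} also hold over $\Z_p^n$ (Theorem~\ref{thm:p}).

\subsection{Comparison with \cite{GS08} and \cite{San19}}

The representation \eqref{eq:GS} is linear, and in that respect it is stronger than Theorem~\ref{thm:main}. In return we use polynomially many subspaces, where the earlier theorems use exponentially many. Those theorems extend to all finite abelian groups \cite{GS08b,San20}, whereas ours cannot. Indeed, an interval of length $\ell<p/2$ in $\Z_p$ has spectral norm $O(\log 2\ell)$, but at least $\ell$ cosets are needed to generate a ring that contains it.

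Our proof builds on both papers. The induction on almost integer-valued functions is due to Green and Sanders. The use of Chebyshev polynomials to obtain additive energy, and the use of high moments on cosets, follow Sanders. Lemmas~\ref{lem:regular}, \ref{lem:cheb} and \ref{lem:energy} are versions of these steps, proved here with the parameters we need. The new ingredient is a polynomial bound on the \emph{dimension} of each piece produced by the induction. It relies on an argument of Nelson and Norin \cite{NN21} from extremal matroid theory.

\subsection{Proof idea}

The Green--Sanders induction writes $f$ as a sum of $O(A)$ pieces. Each piece is the rounding of a function of small spectral norm that is constant on the cosets of some subspace $V$, and it is nonzero on $2^{\poly(A)}$ of these cosets. Listing the cosets is what makes \eqref{eq:GS} exponentially long.

We show that these cosets span a space of dimension only $\poly(A)$. If a set of $2^K$ vectors has rank much larger than $tK$, then some subspace meets it in exactly $t$ linearly independent vectors. On that subspace the piece looks like the indicator of the vectors of Hamming weight one. For $t\gg A^2$ this is incompatible with a small spectral norm, even when exponentially small errors are allowed.

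It follows that only $2^{\poly(A)}$ types of inputs need to be told apart. In the usual sampling argument, a union bound over these types then replaces the union bound over all $2^n$ inputs.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states the results we quote. Section~\ref{sec:2} contains the proofs over $\Z_2^n$, and Section~\ref{sec:p} gives the changes needed for $\Z_p^n$. Section~\ref{sec:open} lists open problems.

\section{Notation and Basic Results}\label{sec:prelim}

\subsection{Fourier transform}

For $\alpha\in\Z_2^n$ let $\chi_\alpha(x)=(-1)^{\langle\alpha,x\rangle}$ and $\hat f(\alpha)=\E_x[f(x)\chi_\alpha(x)]$. We have $|f(x)|\le\sn f$ for all $x$. For a subspace $V$ put $f_V(x)=\E_{v\in V}f(x+v)$. The Fourier transform of $f_V$ equals $\hat f$ on $V^\perp$ and vanishes elsewhere, so
\begin{equation}\label{eq:split}
\sn f=\sn{f_V}+\sn{f-f_V}.
\end{equation}
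If $g$ vanishes outside a subspace $W\supseteq V$ and is constant on the cosets of $V$, then $g$ has the same spectral norm as the function it induces on $W/V$.

A real function $f$ is \emph{$\epsilon$-almost integer} if each of its values is within $\epsilon$ of an integer. For $\epsilon<1/2$ we write $\rd f$ for the function obtained by rounding every value to the nearest integer. We set
\[
\tau(A)=e^{-10A}/8 .
\]
Logarithms are to base $2$, and $\|\cdot\|_r$ is the $L_r$ norm under the uniform distribution.

\subsection{Results that we use}

Khintchine's inequality says that, for $r\ge2$, a sum of $t$ independent uniform signs has $L_r$ norm at most $\sqrt{rt}$. We also need the description of the matroid polytope.

\begin{theorem}[Edmonds \cite{Edm70}]\label{thm:edmonds}
Let $X$ be a finite set of vectors and let $y:X\to\R_{\ge0}$ satisfy $\sum_{\gamma\in Y}y(\gamma)\le\dim\spn(Y)$ for all $Y\subseteq X$. Then there is a random linearly independent set $I\subseteq X$ with $\Pr[\gamma\in I]=y(\gamma)$ for all $\gamma\in X$.
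\end{theorem}

The following is the standard combination of the Balog--Szemer\'edi--Gowers theorem \cite{Gow98} with the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT25,GGMT24}.

\begin{theorem}\label{thm:pfr}
For every prime $p$ there is a constant $C_p$ such that the following holds. Let $K\ge2$, and let $S\subseteq\Z_p^n$ be a nonempty set with $\Pr_{x,y,z\in S}[x-y+z\in S]\ge1/K$. Then there is a subspace $V_0$ with $|V_0|\le|S|$, one of whose cosets contains at least $K^{-C_p}|S|$ points of $S$.
\end{theorem}

Indeed, the first theorem gives $S'\subseteq S$ with $|S'|\ge K^{-O(1)}|S|$ and $|S'+S'|\le K^{O(1)}|S'|$. The second covers $S'$ by $K^{O_p(1)}$ cosets of a subspace of size at most $|S'|$.

\section{Boolean functions with small spectral norm}\label{sec:2}

\subsection{Basic tools}

The goal of this subsection is the following lemma, which splits one local piece off an almost integer function.

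\begin{lemma}[Main Lemma]\label{lem:main}
There is an absolute constant $c\ge2$ such that the following holds. Let $f:\Z_2^n\to\R$ be $\epsilon$-almost integer, with $\sn f\le A$ and $\rd f\ne0$. Let $r>cA$, and suppose that $\epsilon'=\epsilon+3A2^{-r}\le\tau(A)$. Then there are subspaces $V\subseteq W$ such that
\begin{enumerate}
\item $f_V$ is $\epsilon'$-almost integer and $\sn{f_V}\ge1/2$;
\item $\rd{f_V}$ vanishes outside $W$;
\item $\dim(W/V)=O\big(rA^2\,\sn{f_V}^2\big)$.
\end{enumerate}
\end{lemma}

We first find a subspace such that $f$ is concentrated around its mean on \emph{every} coset.

\begin{lemma}\label{lem:regular}
Let $f:\Z_2^n\to\R$ satisfy $\sn f\le A$, let $V_0$ be a subspace and let $r\ge2$. There is a subspace $V\subseteq V_0$ with $\dim(V_0/V)\le64rA^2$ such that, for every $x$,
\[
\Pr_{v\in V}\big[\,|f(x+v)-f_V(x)|\ge1/4\,\big]\le2^{-r}.
\]
\end{lemma}

\begin{proof}
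Put $\lambda=1/(64rA)$ and choose $V\subseteq V_0$ to maximize $\sn{f_V}-\lambda\dim(V_0/V)$. The maximum is nonnegative, so $\dim(V_0/V)\le A/\lambda=64rA^2$.

For a character $\gamma$ of $V$, let $w(\gamma)$ be the sum of $|\hat f(\alpha)|$ over those $\alpha$ for which $\chi_\alpha$ restricts to $\gamma$. Let $\Gamma$ be a subspace of characters of $V$, and let $V'\subseteq V$ be its annihilator. Then $\dim(V/V')=\dim\Gamma$, so the choice of $V$ gives
\begin{equation}\label{eq:spread}
\sum_{\gamma\in\Gamma,\ \gamma\text{ nontrivial}}w(\gamma)=\sn{f_{V'}}-\sn{f_V}\le\lambda\dim\Gamma .
\end{equation}

Fix $x$ and define $g(v)=f(x+v)-f_V(x)$ on $V$. Then $g=\sum_\gamma c_\gamma\gamma$, where the sum is over the nontrivial characters and $|c_\gamma|\le w(\gamma)$. By \eqref{eq:spread} and Theorem~\ref{thm:edmonds} there is a random linearly independent set $I$ with $\Pr[\gamma\in I]=|c_\gamma|/\lambda$. Hence
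\[
g=\lambda\,\E_I\sum_{\gamma\in I}\sgn(c_\gamma)\,\gamma
\qquad\text{and}\qquad \E|I|\le A/\lambda .
\]
For fixed $I$ the summands, evaluated at a uniform $v\in V$, are independent uniform signs. The triangle inequality and Khintchine's inequality give
\[
\|g\|_r\le\lambda\,\E\sqrt{r|I|}\le\sqrt{r\lambda A}=1/8 .
\]
Now apply Markov's inequality to $|g|^r$.
\end{proof}

Next we show that short sums of points of the support must often return to the support.

\begin{lemma}\label{lem:cheb}
Let $f:\Z_2^n\to\R$ be $\tau(A)$-almost integer with $\sn f\le A$, and let $d$ be an odd integer with $8A\le d\le10A$. Let $B$ be a nonempty subset of $\supp\rd f$. Put $b_k=\E\big|\rd f(x_1+\dots+x_k)\big|$, where the $x_i$ are independent and uniform in $B$. Then
\[
\frac34\,b_1\le\sum_{3\le k\le d,\ k\text{ odd}}\frac{d^{k-1}}{k!}\,b_k .
\]
\end{lemma}

\begin{proof}
Let $s(x)=\sgn\rd f(x)$ and $z_\alpha=\E_{x\in B}[s(x)\chi_\alpha(x)]\in[-1,1]$. Define
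\[
a_k=\E\big[s(x_1)\cdots s(x_k)\,f(x_1+\dots+x_k)\big]=\sum_\alpha\hat f(\alpha)z_\alpha^k .
\]
Then $a_1\ge b_1-\tau(A)$ and $|a_k|\le b_k+\tau(A)$. Up to sign, the Chebyshev polynomial of degree $d$ is
\[
T(z)=\sin(d\arcsin z)=\sum_{j=0}^{(d-1)/2}(-1)^j\,\frac{d\prod_{i=1}^{j}\big(d^2-(2i-1)^2\big)}{(2j+1)!}\,z^{2j+1}.
\]
Its coefficients $t_k$ satisfy $t_1=d$ and $|t_k|\le d^k/k!$. Since $|T|\le1$ on $[-1,1]$, we have $|\sum_kt_ka_k|=|\sum_\alpha\hat f(\alpha)T(z_\alpha)|\le A$. Dividing by $d$ gives
\[
b_1\le\frac Ad+\tau(A)e^d+\sum_{3\le k\le d,\ k\text{ odd}}\frac{d^{k-1}}{k!}\,b_k .
\]
The first two terms on the right are each at most $1/8$, and $b_1\ge1$.
\end{proof}

We use this inequality twice. Applied to the whole support, it gives additive structure.

\begin{lemma}\label{lem:energy}
Let $f$ be as in Lemma~\ref{lem:cheb}, and suppose that $S=\supp\rd f$ is nonempty. There is a subspace $V_0$ with $|V_0|\le|S|$, one of whose cosets contains at least $2^{-cA}|S|$ points of $S$. Here $c\ge2$ is an absolute constant.
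\end{lemma}

\begin{proof}
Let $\pi_k=\Pr[x_1+\dots+x_k\in S]$ for independent uniform $x_i\in S$, and let $u_\alpha=\E_{x\in S}\chi_\alpha(x)$. Expanding $\ind S$ gives $\pi_k=|S|2^{-n}\sum_\alpha u_\alpha^{k+1}$. Hence $\pi_k\le\pi_3$ for odd $k\ge3$.

Apply Lemma~\ref{lem:cheb} with $B=S$. Since $|\rd f|\le2A$ we have $b_k\le2A\pi_k$, and so $3/4\le2Ae^{10A}\pi_3$. Thus $\pi_3\ge e^{-11A}$, and Theorem~\ref{thm:pfr} applies.
\end{proof}

The second application is to small subsets of the support. Let $S$ be a set of nonzero vectors. A \emph{claw} in $S$ is a linearly independent set $B\subseteq S$ with $S\cap\spn(B)=B$.

\begin{lemma}\label{lem:claw}
Let $f$ be as in Lemma~\ref{lem:cheb}. Then every claw in $\supp\rd f\setminus\{0\}$ has at most $100A^2$ elements.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cheb} to a claw $B$ of size $t\ge1$, and let $k=2j+1$. A sum of $k$ elements of $B$ is nonzero, so it lies in $\supp\rd f$ only if it lies in $B$. Conditioned on this event, the sum is uniform in $B$ by symmetry. Hence $b_k=b_1\Pr[x_1+\dots+x_k\in B]$.

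If the sum lies in $B$, then all but one of the $k$ positions can be matched into pairs that carry equal elements. There are $(2j+1)!/(2^jj!)$ such matchings, and each is valid with probability $t^{-j}$. Therefore
\[
\frac34\le\sum_{j\ge1}\frac1{j!}\Big(\frac{d^2}{2t}\Big)^j=e^{d^2/(2t)}-1 .
\]
As $e^{1/2}-1<3/4$, this forces $t\le d^2\le100A^2$.
\end{proof}

A small set without large claws has small rank. This is a weak form of the theorem of Nelson and Norin \cite{NN21}, and we include the short proof.

\begin{lemma}\label{lem:rank}
Let $S\subseteq\Z_2^n\setminus\{0\}$, and suppose that every claw in $S$ has at most $t$ elements. Then $\dim\spn(S)\le t\log(|S|+1)$.
\end{lemma}

\begin{proof}
We use induction on $|S|$, the empty set being trivial. Let $B$ be a largest claw in $S$. It is nonempty, since a single vector is a claw. Let $S'$ be the image of $S\setminus B$ in the quotient by $\spn(B)$. Then $0\notin S'$.

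If some element of $S'$ had a unique preimage $x$ in $S$, then $B\cup\{x\}$ would be a larger claw. Hence $|S'|\le(|S|-1)/2$.

Let $B'$ be a claw in $S'$, and let $B''\subseteq S$ consist of one preimage of each element of $B'$. The quotient map is injective on $\spn(B'')$. So an element of $S\cap\spn(B'')$ maps into $S'\cap\spn(B')=B'$, and must therefore lie in $B''$. Thus $B''$ is a claw in $S$, and $|B'|\le t$. By induction,
\[
\dim\spn(S)=|B|+\dim\spn(S')\le t+t\log\frac{|S|+1}2=t\log(|S|+1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $S=\supp\rd f$. Take $V_0$ and $c$ from Lemma~\ref{lem:energy}, and then $V\subseteq V_0$ from Lemma~\ref{lem:regular}. Call a point $y$ \emph{good} if $|f(y)-f_V(y)|<1/4$. In each coset of $V$, at most a $2^{-r}$ fraction of the points are not good.

Fix a coset $x+V$. The values of $\rd f$ at two of its good points differ by less than $1/2+2\epsilon<1$, so they all equal one integer $a$. We have $|f-a|\le\epsilon$ at the good points and $|f-a|\le3A$ everywhere. Averaging gives $|f_V(x)-a|\le\epsilon'$. Thus $f_V$ is $\epsilon'$-almost integer, and $\rd{f_V}=\rd f$ at every good point.

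The set $S$ has density at least $2^{-cA}>2^{-r}$ in some coset of $V_0$, and hence in some coset of $V$. That coset contains a good point of $S$. So $\rd{f_V}\ne0$, which gives $\sn{f_V}\ge1/2$.

Now regard $f_V$ as a function on $\Z_2^n/V$, and let $S_1$ be the support of its rounding. At least half of the points of each coset in $S_1$ belong to $S$. Also $|S|\le2^{cA}|V_0|$. Hence
\[
|S_1|\le2|S|/|V|\le2^{1+cA+64rA^2}.
\]
Let $A'=\max\{1,\sn{f_V}\}$. Then $A'\le2\sn{f_V}$ and $\epsilon'\le\tau(A)\le\tau(A')$. By Lemma~\ref{lem:claw}, every claw in $S_1\setminus\{0\}$ has at most $400\sn{f_V}^2$ elements. By Lemma~\ref{lem:rank}, the span of $S_1$ has dimension $O(rA^2\sn{f_V}^2)$. Let $W$ be the preimage of this span in $\Z_2^n$.
\end{proof}

\subsection{Proofs of Theorems}

Iterating the Main Lemma gives the decomposition behind the first three theorems.

\begin{lemma}\label{lem:decomp}
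Let $f:\Z_2^n\to\Z$ satisfy $\sn f\le A$, and let $0<\delta\le\tau(A)$. There are $k\le2A$ real functions $h_j$ and subspaces $V_j\subseteq W_j$ such that
\begin{enumerate}
\item $h_j$ is constant on the cosets of $V_j$, and $\sum_j\sn{h_j}\le A$;
\item $g_j=\rd{h_j}$ vanishes outside $W_j$, and $\sum_j\max_x|h_j(x)-g_j(x)|\le\delta$;
\item $f=\sum_jg_j$;
\item $D=\sum_j\dim(W_j/V_j)=O(A^4\log(1/\delta))$.
\end{enumerate}
In particular, $D=O(A^5)$ when $\delta=\tau(A)$.
\end{lemma}

\begin{proof}
Since $\log(1/\delta)\ge10A$, we can choose $r=O(\log(1/\delta))$ such that $r>cA$ and $\eta=3A2^{-r}$ satisfies $2^{2A+1}\eta\le\delta$. Put $f_0=f$. As long as $\rd{f_{j-1}}\ne0$, apply Lemma~\ref{lem:main} to $f_{j-1}$ to get $V_j\subseteq W_j$, and set
\[
h_j=(f_{j-1})_{V_j},\qquad f_j=f_{j-1}-h_j .
\]
By \eqref{eq:split}, step $j$ lowers the spectral norm by exactly $\sn{h_j}\ge1/2$. So there are $k\le2A$ steps, and $\sum_j\sn{h_j}\le A$.

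By induction, $h_j$ is $2^{j-1}\eta$-almost integer and $f_j$ is $(2^j-1)\eta$-almost integer. This shows that the hypothesis of Lemma~\ref{lem:main} holds at every step, and it proves Item 2. All these errors are below $1/4$, so $\rd{f_{j-1}}=g_j+\rd{f_j}$. Since $\rd{f_0}=f$ and $\rd{f_k}=0$, Item 3 follows. Finally,
\[
D=O\Big(rA^2\sum_j\sn{h_j}^2\Big)=O(rA^4).\qedhere
\]
\end{proof}

Given such a decomposition, define the \emph{type} of $x$ to be the list that records, for each $j$, whether $x\in W_j$ and, if so, the coset $x+V_j$. There are at most $2^{D+k}$ types.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
We may assume that $f\ne0$. Apply Lemma~\ref{lem:decomp} with $\delta=\min\{\tau(A),\epsilon/2\}$, and let
\[
F=\sum_j\ind{W_j}h_j=\sum_j\sum_{\alpha\in V_j^\perp}\hat h_j(\alpha)\,\ind{W_j}\chi_\alpha .
\]
Since $g_j=\ind{W_j}g_j$, we have $|f-F|\le\epsilon/2$ everywhere.

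Put $a=\sum_j\sn{h_j}\le A$. Choose a pair $(j,\alpha)$ with probability $|\hat h_j(\alpha)|/a$, and let $\phi=\sgn(\hat h_j(\alpha))\ind{W_j}\chi_\alpha$. Then $|\phi|\le1$ and $a\E\phi=F$. For independent copies $\phi_1,\dots,\phi_q$ and a fixed $x$, Hoeffding's inequality gives
\[
\Pr\Big[\Big|\frac aq\sum_{i=1}^q\phi_i(x)-F(x)\Big|>\frac\epsilon2\Big]\le2\exp\Big(-\frac{q\epsilon^2}{8A^2}\Big).
\]
As $\alpha\in V_j^\perp$, each $\phi_i(x)$ depends only on the type of $x$, and so does $F(x)$. By a union bound over the types, there is a sample of size $q=O((D+k)A^2/\epsilon^2)$ that is accurate for all $x$ simultaneously.

Finally, $\ind{W}\chi_\alpha=2\cdot\ind{W\cap\alpha^\perp}-\ind W$ is a signed sum of three indicators of subspaces. Take $m=3q$ and $\theta=a/q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:decomp} with $\delta=\tau(A)$. The value $f(x)$ depends only on the type of $x$. For each $j$, take $W_j$ together with $\dim(W_j/V_j)$ hyperplanes of $W_j$ whose intersection is $V_j$. Membership in these $k+D=O(A^5)$ subspaces determines the type. This proves the first part. For the second part, apply Theorem~\ref{thm:uniform} with $\epsilon=1/3$ to $2f-1$, whose spectral norm is at most $2A+1$.
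\end{proof}

The functions $g_j$ are local, but rounding may have increased their spectral norms. To control the norms we merge the pieces whose subspaces are close to each other.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Apply Lemma~\ref{lem:decomp} with $\delta=\tau(A)$, and let
\[
\rho(i,j)=\max\{\dim V_i,\dim V_j\}-\dim(V_i\cap V_j).
\]
The transform $\hat g_j$ is supported on $V_j^\perp$. Since $|g_j|\le2A$, it satisfies $|\hat g_j|\le2A|W_j|2^{-n}\le2A\cdot2^D/|V_j^\perp|$. Therefore
\begin{equation}\label{eq:overlap}
\sum_\alpha\min\{|\hat g_i(\alpha)|,|\hat g_j(\alpha)|\}\le2A\cdot2^D\frac{|V_i^\perp\cap V_j^\perp|}{\max\{|V_i^\perp|,|V_j^\perp|\}}=2A\cdot2^{D-\rho(i,j)}.
\end{equation}
Let $R=D+\log(16A^3)$, and join $i$ and $j$ by an edge if $\rho(i,j)\le R$. For each connected component $P$ of this graph put $F_P=\sum_{j\in P}g_j$. These functions are integer-valued and add up to $f$.

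Fix $\alpha$. Let $i$ maximize $|\hat g_i(\alpha)|$, and let $Q$ be its component. By the triangle inequality,
\[
\sum_P|\hat F_P(\alpha)|\le|\hat f(\alpha)|+2\sum_{j\notin Q}|\hat g_j(\alpha)|
=|\hat f(\alpha)|+2\sum_{j\notin Q}\min\{|\hat g_i(\alpha)|,|\hat g_j(\alpha)|\}.
\]
Summing over $\alpha$ and using \eqref{eq:overlap} for the pairs in different components, we get
\[
\sum_P\sn{F_P}\le A+4Ak^2\,2^{D-R}\le A+1 .
\]
A nonzero integer-valued function has spectral norm at least $1$, so at most $A+1$ of the $F_P$ are nonzero.

The function $F_P$ vanishes outside $W=\sum_{j\in P}W_j$ and is constant on the cosets of $V=\bigcap_{j\in P}V_j$. Order $P$ so that each member after the first is adjacent to an earlier one. Each new member raises the dimension of the sum of the $V_j$ by at most $R$, and lowers the dimension of their intersection by at most $R$. Hence $\dim(W/V)\le D+2Rk=O(A^6)$.
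\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reduction}]
Each function given by Theorem~\ref{thm:local} induces an integer-valued function of spectral norm at most $A+1$ on a space $W/V$ of dimension $O(A^6)$. Represent it there as in \eqref{eq:GS}, and replace every subspace of $W/V$ by its preimage in $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subcube}]
We use induction on $n$. If $n=0$ then $f$ is an integer, and $|f|\le f^2\le M^2$. Otherwise, group the subcubes according to how they treat $x_n$:
\[
f=(1-x_n)R_0+x_nR_1+R_* .
\]
Here $R_0,R_1,R_*$ are real combinations of subcubes in the first $n-1$ variables, of total weights $w_0,w_1,w_*$, and $w_0+w_1+w_*\le M$. Let $f_0$ and $f_1$ be the restrictions of $f$ to $x_n=0$ and $x_n=1$. The three functions
\[
f_0=R_0+R_*,\qquad f_1=R_1+R_*,\qquad f_1-f_0=R_1-R_0
\]
are integer-valued. According to whether $w_*$, $w_0$ or $w_1$ is the smallest weight, write
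\[
f=(1-x_n)f_0+x_nf_1,\qquad f=f_0+x_n(f_1-f_0),\qquad\text{or}\qquad f=f_1-(1-x_n)(f_1-f_0).
\]
Let $a\le b\le c$ be the three weights in increasing order. In each case the two functions that appear on the right have representations of weights at most $a+b$ and $a+c$. By induction, the number of subcubes needed for $f$ is at most
\[
(a+b)^2+(a+c)^2=(a+b+c)^2+a^2-2bc\le M^2 .\qedhere
\]
\end{proof}

\begin{remark}\label{rem:lower}
By Parseval's identity, all $2^{2^n}$ Boolean functions of $n=\lfloor2\log A\rfloor$ variables have spectral norm at most $A$. There are at most $2^{n^2}$ subspaces of $\Z_2^n$. Hence the second part of Theorem~\ref{thm:main} requires $m=\Omega(A^2/\log^2A)$.
\end{remark}

\begin{remark}\label{rem:real}
Let $|x|$ denote Hamming weight. The function $2^{-|x|}=\prod_i\frac{3+(-1)^{x_i}}4$ has spectral norm $1$. Fix $m$ subspaces. If $n$ is large in terms of $m$, Ramsey's theorem gives four unit vectors such that each subspace contains all or none of them, and also all or none of their four triple sums. The two quadruples span the same space, so they lie in the same subspaces. The function equals $1/2$ on the first and $1/8$ on the second. Thus Theorem~\ref{thm:uniform} fails for real-valued functions when $\epsilon<3/16$.
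\end{remark}

\section{Functions over $\Z_p^n$ with small spectral norm}\label{sec:p}

Let $p$ be an odd prime. The characters are now $\chi_\alpha(x)=e^{2\pi i\langle\alpha,x\rangle/p}$, and $\hat f(\alpha)=\E_x[f(x)\overline{\chi_\alpha(x)}]$. The functions $f$ remain real-valued.

\begin{theorem}\label{thm:p}
Theorems~\ref{thm:main}, \ref{thm:uniform} and \ref{thm:local} hold over $\Z_p^n$, with implied constants that depend on $p$. In the first two the subspaces are affine, and the bound $\theta m\le3A$ becomes $\theta m\le pA$.
\end{theorem}

\begin{proof}
We go through the steps of Section~\ref{sec:2} that use $p=2$. We need one fact: by Jensen's inequality, a sum of $t$ independent mean-zero variables with values in $[-1,1]$ has $L_r$ norm at most that of a sum of $t$ uniform signs.

\emph{Lemma~\ref{lem:regular}.} Replace $\sgn(c_\gamma)\gamma$ by the real part of $(c_\gamma/|c_\gamma|)\gamma$. The formula for $g$ still holds because $g$ is real. For $\gamma\in I$ these variables are independent, have mean zero and lie in $[-1,1]$, so the same moment bound follows.

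\emph{Lemmas~\ref{lem:cheb} and \ref{lem:energy}.} For odd $k$ use the alternating sum $x_1-x_2+\dots+x_k$. Then $a_k=\sum_\alpha\hat f(\alpha)z_\alpha|z_\alpha|^{k-1}$, and
\[
\Big|\sum_kt_ka_k\Big|\le\sum_\alpha|\hat f(\alpha)|\,\big|T(|z_\alpha|)\big|\le A .
\]
Also $\pi_k=|S|p^{-n}\sum_\alpha|u_\alpha|^{k+1}$. Both lemmas follow, with $c$ depending on $p$.

\emph{Lemma~\ref{lem:claw}.} A claw in $S$ is now a linearly independent $B\subseteq S$ such that every element of $S\cap\spn(B)$ is a multiple of an element of $B$. The coefficients of an alternating sum of $k=2j+1$ elements of $B$ add up to $1$. So, as before, the sum lies in $\supp\rd f$ only if it lies in $B$. Let $z$ be the average of $t=|B|$ independent uniform $p$-th roots of unity. By Fourier inversion, the sum lies in $B$ with probability $t\,\E|z|^{2j+2}$. The real and imaginary parts of $z$ each have $(2j+2)$-th moment at most $\frac{(2j+1)!}{2^jj!}t^{-j-1}$, by comparison with signs. Hence
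\[
t\,\E|z|^{2j+2}\le2^{j+1}\,\frac{(2j+1)!}{2^jj!}\,t^{-j}.
\]
Lemma~\ref{lem:cheb} now gives $3/4\le2(e^{d^2/t}-1)$, and so $t\le4d^2\le400A^2$.

\emph{Lemma~\ref{lem:rank}.} Count the one-dimensional subspaces that meet $S$, instead of the points of $S$. Let $B$ be a largest claw, and let $S'$ be the set of nonzero images of $S$ modulo $\spn(B)$. Each line meeting $S'$ is the image of at least two lines meeting $S$, since otherwise $B$ could be enlarged. Claws lift from $S'$ to $S$ as before, so the same induction applies.

Lemmas~\ref{lem:main} and \ref{lem:decomp} and Theorem~\ref{thm:local} now follow by the same proofs, with indices of subspaces being powers of $p$. There are at most $p^{D+k}$ types, and the type is determined by membership in $k+pD$ affine subspaces.

Finally, the real part of $\hat h_j(\alpha)\ind{W_j}\chi_\alpha$ is a combination of at most $p$ indicators of affine subspaces. Its coefficients are at most $|\hat h_j(\alpha)|$ in absolute value, and each indicator depends only on the type. So $F$ is a combination of such indicators of total weight at most $pA$. Sampling them as in the proof of Theorem~\ref{thm:uniform} completes the proof.
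\end{proof}

\section{Conclusions and open problems}\label{sec:open}

We showed that polynomially many subspaces suffice to compute a Boolean function of small spectral norm, however many variables it has.

Our results fall short of the linear representation proposed in \cite{STV17}, because we cannot remove the rounding from Theorem~\ref{thm:uniform}. By Corollary~\ref{cor:reduction} it would suffice to prove a bound of $\poly(A,n)$ for integer-valued functions. The proof of Theorem~\ref{thm:subcube} does not extend directly. It uses the fact that a subcube either fixes a given variable or ignores it, and a general subspace does neither.

We do not know the right exponents in Theorem~\ref{thm:main}. For its second part the answer lies between $2$ and $7$.

Finally, our proofs are existential. Can a Boolean function of spectral norm $A$ be learned exactly, from membership and equivalence queries, in time $\poly(n,A)$? This would extend the theorem of Kushilevitz and Mansour \cite{KM93} from the uniform distribution to all distributions.

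\end{document}
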